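\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\Disk}{{\mathbb D}}
\newcommand{\F}{{\cal F}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\hdim}{\dim_h}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Dimension of $SLE$ curves for all $\kappa$ at once}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
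We drive the Loewner equation for every $\kappa>0$ by the same Brownian path. With probability one, every segment of every one of these $SLE_\kappa$ traces has Hausdorff dimension at least $\min\{1+\frac\kappa8,2\}$, with equality for all $\kappa\notin(4,8)$. For $4<\kappa<8$, each number in $(1+\frac\kappa8,2]$ is the dimension of a continuous trace at exceptional parameters arbitrarily close to $\kappa$.
\end{abstract}

\section{Introduction}

The Schramm-Loewner evolution $SLE_\kappa$ \cite{Schramm} is the family of random curves that describes scaling limits of interfaces in critical planar models. The parameter $\kappa$ governs the roughness of the curve. For each fixed $\kappa$, with probability one every segment has Hausdorff dimension
\begin{equation}\label{formula}
 d=\min\left\{1+\frac\kappa8,\,2\right\}.
\end{equation}
The upper bound is due to Rohde and Schramm \cite{RS} and the lower bound to Beffara \cite{Beffara}. Lawler \cite[Theorem 4.1]{L} gave a second proof for $\kappa<8$, based on the reverse Loewner flow.

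For fixed $\kappa<8$ much more is now known. The $d$-dimensional Minkowski content exists \cite{LR}. An exact Hausdorff gauge was found in \cite{OpenAI}, and Zhan identified the resulting measure with the natural length \cite{Z1} and proved a uniform dimension theorem in natural time \cite{Z2}. Each of these results discards a null set that depends on $\kappa$. However, the Loewner equation builds all of the processes from a single Brownian path, and this raises two questions.
\begin{itemize}
\item Does \eqref{formula} hold with probability one for all $\kappa$ simultaneously?
\item If not, where does it fail, and which dimensions occur?
\end{itemize}

The published work on this coupling concerns existence and continuity. Johansson Viklund, Rohde, and Wong \cite{JRW} showed that the curves exist and vary continuously for $\kappa<8(2-\sqrt3)$, and Friz, Tran, and Yuan \cite{FTY} extended this to $\kappa<8/3$. Continuity of the welding for $\kappa\le4$ is proved in \cite{BMS}. Such results do not settle the dimension, which is neither upper nor lower semicontinuous under uniform convergence.

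We answer both questions over the whole range $0<\kappa<\infty$. The dimension is never smaller than $d$, and it equals $d$ for all $\kappa$ outside $(4,8)$. In every subinterval of $(4,8)$ the formula fails, and all larger dimensions up to $2$ occur. There are even values of $\kappa$ for which the trace is a continuous curve all of whose segments have positive area.

Let us sketch the arguments. For the lower bound we follow \cite{L} in putting a Frostman measure on a set of good times. Our good times are defined by one open condition, repeated at every scale. The same times are then good for a whole interval of $\kappa$, and no union bound over $\kappa$ is needed. For the upper bound we differentiate the reverse flow in $\kappa$. This costs a factor equal to the largest value of $1/\sin(\arg)$ along the flow, and we can afford the factor when $\kappa<4$.

For $4<\kappa<8$ the curve encloses open regions, called bubbles, which it never enters. We show that an arbitrarily small, carefully chosen change of $\kappa$ makes the curve enter a given bubble just before it closes, and cut out smaller bubbles in prescribed places. The rest of the curve hardly moves. By repeating this we force a limiting curve through a prescribed Cantor set, much as in the classical constructions of Osgood and of Denjoy and Riesz.

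The results are stated in Section \ref{defsec}, and Section \ref{prelsec} has some preliminaries. Section \ref{lowersec} proves the lower bound assuming one estimate for the reverse flow. That estimate is proved in Section \ref{derivsec}, along with the one needed for the upper bound in Section \ref{uppersec}. The exceptional values of $\kappa$ are constructed in Section \ref{excsec}.

\section{One Brownian motion for all $\kappa$}\label{defsec}

\subsection{Schramm-Loewner evolution ($SLE$)}

See \cite[Chapters 3, 4, 6]{LBook} for the standard facts in this subsection. Let $B$ be a standard Brownian motion with augmented filtration $\F_t$. As in \cite{L}, we use the parameter $a=2/\kappa$. For $s\ge0$ and $z\in\overline\Half$, let
\begin{equation}\label{loewner}
 Z_{s,t}(z)=z+\int_s^t\frac{a\,dv}{Z_{s,v}(z)}+B_t-B_s
\end{equation}
up to the time $T_s(z)$ at which the solution reaches $0$. For $t>s$ the hull $K_{s,t}=\{z:T_s(z)\le t\}$ is compact and is the closure of its part in $\Half$. The map $Z_{s,t}$ takes $H_{s,t}=\Half\setminus K_{s,t}$ conformally onto $\Half$, and we write $f_{s,t}$ for its inverse. We omit $s$ when $s=0$, so that $f_t=f_s\circ f_{s,t}$. We add a superscript $a$ when the parameter varies. The hulls in the usual normalization, with driving function $-\sqrt\kappa B$, are $\sqrt\kappa\,K_t$.

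Until they reach $0$, solutions of \eqref{loewner} depend continuously on $a$, $z$, and $B$. In particular $f^a_{s,t}(w)$ is jointly continuous in all of its variables for $w\in\Half$.

\begin{definition}
A time $t$ is {\em accessible} if $\gamma(t)=\lim_{y\to0+}f_t(iy)$ exists. In that case $\gamma(t)\in K_t$. We write $\gamma[t_1,t_2]$ for the set of points $\gamma(t)$ with $t\in[t_1,t_2]$ accessible, and we define $\gamma_s(t)$ in the same way from $f_{s,t}$. The chain is {\em generated by a curve} if there is a continuous curve such that each $H_t$ is the unbounded component of the complement in $\Half$ of its image of $[0,t]$.
\end{definition}

If the chain is generated by a curve, then each $f_t$ extends continuously to $\overline\Half$, every time is accessible, and the curve is $\gamma$. For fixed $\kappa<8$ this happens with probability one, and $\hdim\gamma[0,\infty)\le d$ \cite{RS}.

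For fixed $4<\kappa<8$ we also have $\dist(0,H_t)\to\infty$ \cite{RS}. By scaling, $K_t$ contains a half disk about $0$ for every $t>0$. The components of $\Half\setminus\gamma[0,\infty)$ are called {\em bubbles}. On each bubble $T$ is a finite constant, the time at which the bubble is {\em closed}.

\subsection{Results}

\begin{theorem}\label{main}
With probability one the following hold.
\begin{enumerate}
\item[(i)] For every $\kappa>0$ and all $0\le t_1<t_2$, $\hdim\gamma[t_1,t_2]\ge d$.
\item[(ii)] For every $\kappa\in(0,4]\cup[8,\infty)$ and all $t_1<t_2$, $\hdim\gamma[t_1,t_2]=d$.
\item[(iii)] For every $D\in(\frac32,2]$ there is a dense set of $\kappa$ in $(4,8(D-1))$ for which the chain is generated by a curve and
\[ \hdim\gamma[t_1,t_2]=D\quad\mbox{for all }t_1<t_2. \]
If $D=2$, these $\kappa$ can be chosen so that every $\gamma[t_1,t_2]$ has positive area.
\end{enumerate}
\end{theorem}

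The condition $\kappa<8(D-1)$ says that $d<D$. By (i) and (ii), the interval in (iii) cannot be enlarged. The same construction gives the following.

\begin{theorem}\label{cantor}
With probability one the following holds. Let $\kappa_0\in(4,8)$ be rational, and let $E$ be any compact, totally disconnected subset of a bubble of the $SLE_{\kappa_0}$ curve. Then there are $\kappa$ arbitrarily close to $\kappa_0$ for which the chain is generated by a curve $\gamma$ with
\[ E\subset\gamma[0,\infty),\qquad \hdim\left(\gamma[0,\infty)\setminus E\right)=1+\frac\kappa8. \]
\end{theorem}

\begin{remark}
For $\kappa\le4$ the sets in Theorem \ref{main} are curves; see Section \ref{uppersec}. For $\kappa>4$, parts (i) and (ii) neither assume nor assert that there is a curve. The exceptional set of $\kappa$ has Lebesgue measure zero by Fubini's theorem. We do not determine its Hausdorff dimension.
\end{remark}

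\section{Some preliminaries}\label{prelsec}

\subsection{Reverse time}

Fix $t$ and $w=x+iy\in\Half$. The process $h_v=X_v+iY_v=f_{t-v,t}(w)$ solves
\begin{equation}\label{reverse}
 dh_v=-\frac a{h_v}\,dv+d\tilde B_v,\qquad h_0=w,
\end{equation}
where $\tilde B_v=B_{t-v}-B_t$ is a standard Brownian motion. Let $u_v=\int_0^v|h_s|^{-2}ds$, and let $h'_v$ denote the derivative in $w$. Then
\begin{equation}\label{basic}
 Y_v=ye^{au_v}\le\sqrt{y^2+2av},\qquad
 h_v'=\exp\int_0^v\frac{a\,ds}{h_s^2},\qquad |h_v'|\le\frac{Y_v}y .
\end{equation}
We also use the standard bounds \cite[Sections 3.4, 4.1]{LBook}
\begin{equation}\label{displace}
 \sup_{w\in\Half}|f_{s,t}(w)-w|+\sup_{z\in K_{s,t}}|z|
 \le C\Big(\sqrt{a(t-s)}+\max_{s\le v\le t}|B_v-B_s|\Big).
\end{equation}

\subsection{A tree of good times}

Fix an integer $N\ge2$. For a word $\sigma=j_1\cdots j_k$ in the letters $0,\ldots,N-1$, let
\[ t_\sigma=\sum_{i\le k}j_iN^{-i},\qquad
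 B^\sigma_t=N^{k/2}\,(B_{t_\sigma+tN^{-k}}-B_{t_\sigma}),\quad 0\le t\le1. \]
Suppose that for each letter $j$ we are given an event $G_j$ for a Brownian path, depending only on the path during $[0,j/N]$. Call $\sigma$ {\em good} if $B^{j_1\cdots j_{i-1}}\in G_{j_i}$ for all $i\le k$. An infinite word is good if all of its initial segments are. The next lemma is the usual second moment argument from fractal percolation.

\begin{lemma}\label{tree}
Suppose $1<b<m:=\sum_j\Prob(G_j)$. With positive probability there is a finite nonzero measure $\mu$ on the good infinite words such that
\[ \sum_{k\ge0}b^k\sum_{|\sigma|=k}\mu[\sigma]^2<\infty, \]
where $[\sigma]$ is the set of words that begin with $\sigma$.
\end{lemma}

\begin{proof}
The $k$ conditions that make $\sigma$ good concern nonoverlapping time intervals before $t_\sigma$. They are therefore independent of each other and of $B^\sigma$. Let $\mu_n$ give mass $m^{-n}$ to each good word of length $n$, and let $Q_n=Q_n(B)$ be its total mass. Then $\E Q_n=1$ and $Q_n=m^{-1}\sum_j1_{G_j}Q_{n-1}(B^j)$. Dropping the indicators in the off-diagonal terms gives
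\[ \E Q_n^2\le m^{-1}\,\E Q_{n-1}^2+N^2m^{-2}. \]
Hence $\E Q_n^2\le C$, and $\E\sum_{|\sigma|=k}\mu_n[\sigma]^2\le Cm^{-k}$ for $k\le n$. By the Paley-Zygmund and Markov inequalities there are $p>0$ and $C'$ such that for each $n$, with probability at least $p$,
\[ Q_n\ge\frac12,\qquad\sum_{k\le n}b^k\sum_{|\sigma|=k}\mu_n[\sigma]^2\le C'. \]
With probability at least $p$ this holds for infinitely many $n$, and we let $\mu$ be a subsequential limit.
\end{proof}

We will use the lemma with events described by the maps
\[ \phi_j(w)=f_{j/N}(w/\sqrt N). \]
If $\sigma=j_1\cdots j_k$, then scaling gives
\begin{equation}\label{compose}
 \Phi_\sigma(w):=f_{t_\sigma}(N^{-k/2}w)=\phi_{j_1}\circ\cdots\circ\phi_{j_k}(w),
\end{equation}
where the $i$th map on the right is computed from $B^{j_1\cdots j_{i-1}}$.

\subsection{A lemma about conformal maps}

Let $\Delta(t,y)=y\,|f_t'(iy)|$.

\begin{lemma}\label{shift}
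With probability one, for all $N,t_0,a_1<\infty$ there is a $C$ such that
\[ |f_t(iy')-f_s(iy)|+\Delta(t,y')\le C\,[\log(3/y)]^C\,\Delta(s,y) \]
whenever $a\le a_1$, $0<y/N\le y'\le y\le1$, and $0\le s\le t\le\min\{s+y^2,t_0\}$.
\end{lemma}

\begin{proof}
By \eqref{basic}, \eqref{displace}, and L\'evy's modulus of continuity, $f_{s,t}(iy')/y$ lies in $[-R,R]\times[1/R,R]$ with $R=C\log(3/y)$, and $y'|f_{s,t}'(iy')|\le Cy$. The derivative of a conformal map of $\Half$ varies in modulus by a factor of at most $(2R)^C$ on this rectangle \cite[Lemma 3.7]{L}. Apply this to $w\mapsto f_s(yw)$ and use $f_t=f_s\circ f_{s,t}$.
\end{proof}

\section{Proof of the lower bound}\label{lowersec}

Here we prove Theorem \ref{main}(i) from the following estimate, which concerns one value of $a$ and one scale. It is proved in Section \ref{onesec}.

\begin{proposition}\label{onestep}
Let $a>0$ and $0<\alpha<d$. There are $N$, $\rho\in(0,\frac12)$, and a closed disk $Q\subset\Half$ containing $i$ such that
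\[ \sum_{j=0}^{N-1}\Prob\left\{\phi_j(Q)\subset{\rm int}\,Q,\ \ \rho<|\phi_j'|<\tfrac12\mbox{ on }Q\right\}>\rho^{-\alpha}. \]
\end{proposition}

Apply the proposition at $a_0$. Let $J$ be a compact neighborhood of $a_0$, and let $G_j$ be the event that the displayed conditions hold for all $a\in J$. The conditions are open, so $\sum_j\Prob(G_j)>\rho^{-\alpha}$ if $J$ is small. Suppose that the event of Lemma \ref{tree} occurs with $b=\rho^{-\alpha}$, and take any $a\in J$.

Let $\omega$ be a good infinite word with initial segments $\sigma_k$, and let $t_\omega=\lim t_{\sigma_k}$. By \eqref{compose}, the sets $\Phi_{\sigma_k}(Q)$ decrease to a point of $Q$, and $\Delta(t_{\sigma_k},N^{-k/2})=|\Phi_{\sigma_k}'(i)|\le2^{-k}$. Lemma \ref{shift} gives
\[ |f_{t_\omega}(iy)-\Phi_{\sigma_k}(i)|\le Ck^C2^{-k},\qquad N^{-(k+1)/2}\le y\le N^{-k/2}. \]
Thus $t_\omega$ is accessible and the point is $\gamma(t_\omega)$. It depends continuously on $\omega$.

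Suppose that two good words $\omega,\omega'$ agree in exactly their first $k$ letters, and that $\omega'$ has the larger next letter. Let $\sigma$ consist of the first $k+1$ letters of $\omega'$. Then $t_\omega\le t_\sigma$, so $\gamma(t_\omega)\notin H_{t_\sigma}=\Phi_\sigma(\Half)$. On the other hand, $\gamma(t_{\omega'})\in\Phi_\sigma(Q)$, and $|\Phi_\sigma'|\ge\rho^{k+1}$ on $Q$. The Koebe $(1/4)$-theorem gives
\[ |\gamma(t_\omega)-\gamma(t_{\omega'})|\ge c\,\rho^k. \]
The measure $\mu$ has no atoms because $b>1$. Therefore
\[ \iint\frac{\mu(d\omega)\,\mu(d\omega')}{|\gamma(t_\omega)-\gamma(t_{\omega'})|^\alpha}
 \le C\sum_kb^k\sum_{|\sigma|=k}\mu[\sigma]^2<\infty. \]
By Frostman's lemma \cite[Theorem 4.13]{Falconer}, $\hdim(\gamma^a[0,1]\cap\Half)\ge\alpha$. This holds for all $a\in J$ on a single event of positive probability.

By scaling and independence of increments, with probability one every time interval contains an interval $[s,s']$ such that $\hdim(\gamma_s^a[s,s']\cap\Half)\ge\alpha$ for all $a\in J$. The conformal map $f_s^a$ takes this set into $\gamma^a[s,s']$ and preserves its dimension. For each rational $\alpha$, countably many such $J$ cover the set of $a$ with $d>\alpha$. This proves (i).

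\section{Derivative estimates for the reverse flow}\label{derivsec}

\subsection{The martingale}

Consider \eqref{reverse} and let $R_v=|h_v|/Y_v\ge1$. For $r>0$ put
\[ \lambda=r+\frac r{2a}-\frac{r^2}{4a},\qquad\zeta=r-\frac{r^2}{4a},\qquad q=2a+\frac12-r. \]
By \cite[Proposition 5.2]{L}, which builds on \cite{RS},
\[ M_v=|h_v'|^\lambda\,(Y_v/y)^\zeta\,R_v^r \]
is a martingale. The same It\^o calculation shows that for any $p$ the drift of $M_vR_v^p$ is
\begin{equation}\label{drift}
 \frac p2\,M_vR_v^p\left[(p-2q)(1-R_v^{-2})+R_v^{-2}\right]du_v .
\end{equation}
Note that
\begin{equation}\label{sum}
 \lambda+\zeta=2+(r-1)\Big(2-\frac r{2a}\Big)=1+r+(r-1)\Big(1-\frac r{2a}\Big).
\end{equation}
If $r\le4a$, then $\zeta\ge0$, and \eqref{basic} gives
\begin{equation}\label{simple}
 |h_v'|^{\lambda+\zeta}\le|h_v'|^\lambda\,(Y_v/y)^\zeta\le M_v .
\end{equation}

\subsection{Proof of Proposition \ref{onestep}}\label{onesec}

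This is a weak form of the analysis in \cite[Section 5]{L}. Take $w=i$ and $0<r<2a+\frac12$, and run \eqref{reverse} for all time. Let $\Prob^*$ be the measure obtained by weighting by $M$. Under $\Prob^*$ the drift of $X$ is $(r-a)X/|h|^2$. In the clock $u$, the process $V=\sinh^{-1}(X/Y)$ satisfies
\[ dV=-q\tanh V\,du+dW \]
for a standard Brownian motion $W$. Its invariant density is a multiple of $\cosh^{-2q}$, under which $\cosh^{-2}$ has mean $2q/(2q+1)$. We have $d\log(|h'|/Y)=-2a\cosh^{-2}V\,du$. The ergodic theorem therefore gives, $\Prob^*$-almost surely,
\begin{equation}\label{ergodic}
 |h_t'|=Y_t^{1-\vartheta+o(1)},\qquad\vartheta=\frac{4q}{2q+1}.
\end{equation}

We claim that the variables $h_t/\sqrt t$, $t\ge1$, are tight in $\Half$ under $\Prob^*$. Indeed, $\E^*X_t^2\le Ct$ and $Y_t^2\le1+2at$. Also $Y$ reaches $e^{au}$ at time $\int_0^ue^{2av}\cosh^2V_v\,dv$. By comparison with a stationary solution $\hat V$, this time is stochastically at most $e^{2au}\int_{-\infty}^0e^{2av}\cosh^2\hat V_v\,dv$. The integral is finite because $\hat V_v=o(|v|)$. This bounds $Y_t/\sqrt t$ below in probability and proves the claim.

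Now $\phi_j$ has the law of $N^{-1/2}f_j$. Hence there is a compact $Q_0\subset\Half$ such that for $N/2\le j<N$ the event
\[ \phi_j(i)\in Q_0,\qquad|\phi_j'(i)|=N^{-\vartheta/2+o(1)} \]
has weighted probability at least $1/2$, for a suitable deterministic error term as $N\to\infty$. Dividing by the weight, we see that its probability is at least $N^{-[\lambda(1-\vartheta)+\zeta]/2+o(1)}$.

Choose $Q$ with $Q_0\cup\{i\}$ in its interior. For large $N$, the distortion theorem shows that this event implies the one in the proposition, with $\rho=N^{-\vartheta/2+o(1)}$. The sum of the probabilities is at least $\rho^{-\alpha(r)+o(1)}$, where
\[ \alpha(r)=\lambda+\frac{2-\lambda-\zeta}\vartheta=\lambda+\frac{(1-r)(4a-r)}{2a\vartheta}. \]
If $a>1/4$, take $r=1$, for which $\alpha(r)=1+\frac1{4a}=d$. If $a<1/4$, take $r=4a$, for which $\alpha(r)=2$. If $a=1/4$, then $q=1-r$ and $\alpha(r)\to2$ as $r\to1-$. In each case we can arrange that $\alpha(r)>\alpha$. \qed

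\subsection{An estimate that is uniform in $a$}

\begin{proposition}\label{uniform}
Let $J\subset(\frac12,\infty)$ be a compact interval of positive length, $1\le r<2\min J$, and $t_0<\infty$. There is a $C$ such that for $t\le t_0$ and $0<y\le1$,
\[ \E\left[\sup_{a\in J}\,|f_t'(iy)|^\lambda\left(\frac{\Im f_t(iy)}y\right)^\zeta\right]\le C\log^3(3/y). \]
Here $f_t$, $\lambda$, and $\zeta$ all depend on $a$.
\end{proposition}

\begin{proof}
Let $F(a)$ be the quantity inside the supremum. Let $h_0=iy$, $n=\log(3/y)$, and $L=L(a)=\max_{v\le t}R_v$. By \eqref{basic}, $u_t\le C_0n$. Differentiating \eqref{reverse} in $a$ gives
\[ |\partial_ah_v|=\left|\int_0^v\frac{h_v'}{h_s'}\,\frac{ds}{h_s}\right|
 \le\int_0^v\frac{Y_v}{Y_s}\,\frac{ds}{|h_s|}=Y_v\int_0^vR_s\,du_s\le C_0nL\,Y_v . \]
Thus $|\partial_a\log Y_t|\le C_0nL$, and the formula for $h'$ gives $|\partial_a\log|h_t'||\le Cn^2L$. Both $\log|h_t'|$ and $\log(Y_t/y)$ are $O(n)$. It follows that $|F'(a)|\le Cn^2L(a)F(a)$, and hence
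\[ \sup_JF\le Cn^2\int_JL(a)F(a)\,da. \]

Since $F\le M_t$, it remains to show that $\E[LM_t]\le Cn$. Because $r<2\min J$, there is a $p\in(1,2]$ with $p\le2q$ throughout $J$. The drift \eqref{drift} is then at most $M_v\,du_v$. So $M_v(R_v^p+C_0n-u_v)$ is a nonnegative supermartingale for $v\le t$. If $\tau_k$ is the first time that $R_v\ge2^k$, then
\[ \E[M_t;L\ge2^k]=\E[M_{\tau_k};\tau_k\le t]\le(1+C_0n)\,2^{-kp}. \]
Multiply by $2^{k+1}$ and sum over $k\ge0$.
\end{proof}

\section{Upper bound}\label{uppersec}

We prove Theorem \ref{main}(ii). The upper bound is trivial for $\kappa\ge8$, and the single value $\kappa=4$ is covered by \cite{RS}. It suffices to treat $t\le t_0$ and $a\in J$, with $J$ as in Proposition \ref{uniform}. Let ${\cal D}_k=4^{-k}\Z\cap[0,t_0]$.

First take $1<r<2\min J$, so that $\lambda+\zeta\ge1+r$ by \eqref{sum}. Choose $\theta>0$ with $(1-3\theta)(1+r)>2$. By \eqref{simple} and Proposition \ref{uniform},
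\[ \Prob\{\Delta^a(s,2^{-k})\ge2^{-3\theta k}\mbox{ for some }a\in J,\ s\in{\cal D}_k\}
 \le Ck^3\,4^k\,2^{-k(1-3\theta)(1+r)}. \]
The Borel-Cantelli lemma and Lemma \ref{shift} give a random $C$ such that
\begin{equation}\label{holder}
 \Delta^a(t,y)\le Cy^{2\theta},\qquad a\in J,\quad t\le t_0,\quad y\le1 .
\end{equation}
In particular $f_t(iy)$ converges uniformly as $y\to0$, so the chain is generated by a curve \cite[Theorem 4.1]{RS}.

Next take $r=1$, so that $\lambda=d$ and $\zeta=2-d$. Proposition \ref{uniform} and the Borel-Cantelli lemma show that for all large $k$ and all $a\in J$,
\begin{equation}\label{dsum}
 \sum_{s\in{\cal D}_k}\Delta(s,2^{-k})^d\,[\Im f_s(i2^{-k})]^{2-d}\le k^5 .
\end{equation}

Fix $a\in J$ and $\eta>0$, and suppose that $\Im\gamma(t)>2\eta$. By \eqref{holder}, the positive sequence $2^{\theta k}\Delta(t,2^{-k})$ tends to zero. So infinitely many of its terms are at least as large as all later ones. For these $k$, the distortion theorem gives $|\gamma(t)-f_t(i2^{-k})|\le C\Delta(t,2^{-k})$. By Lemma \ref{shift}, for infinitely many $k$ the point $\gamma(t)$ lies in one of the disks
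\[ \left\{z:|z-f_s(i2^{-k})|\le Ck^C\Delta(s,2^{-k})\right\},\qquad s\in{\cal D}_k,\quad\Im f_s(i2^{-k})>\eta. \]
If $\alpha>d$, then by \eqref{holder} and \eqref{dsum} the $\alpha$th powers of the radii have a finite sum over all $k$ and $s$. Hence $\hdim(\gamma[0,t_0]\cap\{\Im z>2\eta\})\le d$. Since $\eta$ is arbitrary and $\hdim\R<d$, this proves (ii).

\section{Exceptional values of $\kappa$}\label{excsec}

In this section all parameters lie in $(\frac14,\frac12)$, which corresponds to $4<\kappa<8$. We write $a_0$ for a fixed rational parameter. A {\em rational interval} is a compact interval $[s,s']$ with rational $0\le s<s'$. We work on the event that the facts recalled in Section \ref{defsec} hold for all rational parameters and all rational starting times.

\subsection{Change of time}

Fix $z\in\Half$. We now write $Z_t(z)=X_t+iY_t$ for the forward flow, and
\[ S_t=\frac{Y_t}{|Z_t|},\qquad\Upsilon_t=\frac{Y_t}{|Z_t'|},\qquad u_t=\int_0^t\frac{ds}{|Z_s|^2}. \]
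The conformal radius of $H_t$ at $z$ is $2\Upsilon_t$, and
\begin{equation}\label{forward}
 Y_t=Y_0e^{-au_t},\qquad d\log\Upsilon_t=-2aS_t^2\,du_t .
\end{equation}
For fixed $a$, in the clock $u$, the process $V=\sinh^{-1}(X/Y)$ satisfies
\[ dV=\nu\tanh V\,du+dW,\qquad\nu=2a-\tfrac12>0 . \]
Hence $|V|/u\to\nu$. Since $S=1/\cosh V$, we have $S=e^{-\nu u+o(u)}$ and $\Upsilon_{T-}>0$. Also $|Z|=Y\cosh V$ and $|V_u|\le|V_0|+\nu u+|W_u|$, which gives
\begin{equation}\label{lifetime}
 T(z)\le4|z|^2\int_0^\infty e^{-(1-2a)u+2|W_u|}\,du<\infty .
\end{equation}

\subsection{Continuity in probability}

The {\em record} of a rational interval $I=[s,s']$ at the parameter $a$ consists of
\begin{itemize}
\item the curve $\gamma_s$ on $I$, with uniform convergence;
\item the map $f_{s,s'}$, with uniform convergence on bounded subsets of $\overline\Half$;
\item the numbers $T_s(w)\wedge s'$ for rational $w\in\Half$, with pointwise convergence.
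\end{itemize}
It takes values in a metric space and depends only on the increments of $B$ in $I$.

\begin{lemma}\label{record}
As $a\to a_0$, each record converges in probability to the record at $a_0$.
\end{lemma}

\begin{proof}
We may assume that $I=[0,t]$. Uniform convergence in probability of the curves holds for every $\kappa\ne8$ by \cite[Theorem 1.2]{FTY}.

For the maps, fix $r\in(2a_0,1)$. By \eqref{sum} there is a $\theta>0$ such that $(1-\theta)(\lambda+\zeta)\ge1+r+\theta$ for $a$ near $a_0$. By \eqref{simple}, $\E|f_t'(w)|^{\lambda+\zeta}\le(|w|/\Im w)^r$. So the probability that $|f_t'(x+i2^{-k})|>2^{(1-\theta)k}$ for some $x\in2^{-k}\Z\cap[-R,R]$ is at most $C_R2^{-\theta k}$. By the distortion theorem, outside an event of probability $C_R2^{-\theta k}$ we have $|f_t'(x+iy)|\le Cy^{\theta-1}$ for all $|x|\le R$ and $y\le2^{-k}$. The constants are uniform in $a$. Together with locally uniform convergence in $\Half$, this gives the claim.

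Finally, stop when $|Z^{a_0}(w)|$ reaches $\epsilon$. If $a$ is near $a_0$, then with high probability $Z^a(w)$ is still defined and has modulus at most $2\epsilon$. By \eqref{lifetime}, both remaining lifetimes are $O(\epsilon^2)$ in probability.
\end{proof}

For $I=[s,s']$ let $A_I=f_s(K_{s,s'})$. This is the closure of $\{z\in\Half:s<T(z)\le s'\}$, and it contains $\gamma(I)$. We say that a compact set is {\em enclosed during $I$} if it lies in one bubble, closed at a time in the interior of $I$.

\begin{lemma}\label{stable}
Let $a_n\to a$, all rational, and let $I=[s,s']$ be a rational interval. Suppose that $f_s^{a_n}\to f_s^a$ uniformly on bounded subsets of $\overline\Half$. Then every neighborhood of $A_I^a$ contains $A_I^{a_n}$ for large $n$. If the record of $I$ converges as well, then $\gamma^{a_n}\to\gamma^a$ uniformly on $I$, and a compact set that is enclosed during $I$ for $a$ is also enclosed during $I$ for $a_n$ when $n$ is large.
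\end{lemma}

\begin{proof}
The hulls $K^{a_n}_{s,s'}$ are uniformly bounded, and their limit points lie in $K^a_{s,s'}$ by continuity of \eqref{loewner}. This gives the first claim. The second follows from $\gamma=f_s\circ\gamma_s$.

For the third, let $E$ be the set. Then $Z^a_s(E)$ lies in a bubble of $\gamma_s^a$. Choose a compact connected neighborhood $E'$ of $Z_s^a(E)$ in this bubble, and a rational $w\in E'$. For large $n$ we have $Z_s^{a_n}(E)\subset E'$, the curve $\gamma_s^{a_n}[s,s']$ misses $E'$, and $T_s^{a_n}(w)<s'$. So $E'$ lies in a bubble of $\gamma_s^{a_n}$ closed before time $s'$.
\end{proof}

\subsection{Patterns}

\begin{definition}
A {\em pattern} in a domain $U$ is a finite collection $\cP=(P_i,O_i)$, where the $O_i$ are Jordan domains with disjoint closures in $U$ and each $P_i\subset O_i$ is a closed Jordan domain. A chain {\em carves} $\cP$ during $(t,t')$ if there are disjoint rational intervals $I_i\subset(t,t')$ such that $P_i$ is enclosed during $I_i$ and $A_{I_i}\subset O_i$. A pattern $(P_i',O_i')$ is {\em tighter} than $\cP$ if $P_i\subset{\rm int}\,P_i'$ and $\overline{O_i'}\subset O_i$.
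\end{definition}

The intervals can be shrunk about the closing times, so requiring them to be rational is no restriction. A chain that carves a tighter pattern also carves $\cP$. There is always a tighter pattern made of polygons with rational vertices; we call such patterns rational. If the image of a pattern under a conformal map is tighter than $\cP$, the same is true for all nearby conformal maps.

We need the following consequence of \cite[Lemmas 2.3 and 2.5]{MW}. Let $4<\kappa<8$ and $\epsilon>0$, and take a simple path that starts at $0$ and lies in $\Half$ except at its endpoints. With positive probability $\gamma$ comes within $\epsilon$ of the terminal point before leaving the $\epsilon$-neighborhood of the path. If the terminal point is real, then with positive probability $\gamma$ hits $\R$ within $\epsilon$ of it before leaving that neighborhood.

\begin{lemma}\label{carve}
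Let $\cP$ be a pattern in the unit disk $\Disk$, and let ${\cal M}$ be a compact set of M\"obius maps of $\Disk$ onto $\Half$. There are $p_1>0$ and $C_1<\infty$ such that for all $g\in{\cal M}$ and all rational $a$ near $a_0$, the chain carves $g(\cP)$ during $(0,C_1)$ with probability at least $p_1$.
\end{lemma}

\begin{proof}
By passing to tighter patterns and using compactness, we reduce to one pattern $(P_i,O_i)$ in $\Half$. By Lemmas \ref{record} and \ref{stable}, it is enough to show that the chain with $a=a_0$ carves it with positive probability. We treat the indices in turn, using the strong Markov property. Suppose that the sets $\overline{O_j}$, $j\ge i$, lie outside the current hull.

Choose a Jordan domain $O\supset P_i$ with $\overline O\subset O_i$. With positive probability the curve follows a path to $O$ that avoids the later sets. It then first reaches $\overline O$ at a time $s$ when $O$ and the $\overline{O_j}$, $j>i$, still lie in $H_s$. For real $x\ne0$ we have $f_s(x)\in\gamma[0,s)\cup\R$. So $0$ is the only preimage of $\gamma(s)$ under $f_s$, and $Z_s(\partial O)$ is a simple loop in $\Half\cup\{0\}$ through $0$.

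Follow this loop from $0$ almost to its end, and then go to $\R$ along a small circle about $0$. This gives a simple path which, together with a short real segment, surrounds $Z_s(P_i)$. A neighborhood of the path and the segment is mapped by $f_s$ into $O_i\setminus P_i$. With positive probability $\gamma_s$ follows the path closely and hits $\R$ near its end. Then $P_i$ lies in a bubble. The boundary of the new part of the hull is in the Jordan domain $O_i$, so all of the new part is in $O_i$. This remains true for a short additional time. We have found $I_i$, and the later sets are still outside the hull.
\end{proof}

\subsection{Reopening a bubble}

The main step is the following.

\begin{proposition}\label{reopen}
With probability one the following holds. Let $\cP$ be a pattern in a bubble of $\gamma^{a_0}$ that is closed at time $T$, and let $\eta>0$. Then there is a rational $a$ with $|a-a_0|<\eta$ whose chain carves $\cP$ during $(T-\eta,T+\eta)$.
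\end{proposition}

The proof uses two lemmas. The first says that just before time $T$, a tiny interval of parameters spreads the images of a point $z$ along a nearly real segment whose length is comparable to its distance from $0$. The second finds a point of this segment at which the sine $S$ becomes of order one again, with little loss of conformal radius.

Fix $z\in\Half$. Quantities without a superscript refer to $a_0$. Choose $\beta\in(0,1)$ with $a_0(1-e^{-2\beta})\le\nu/4$. For large $n$ let $J_n=[a_0,a_0+\frac1n]$ and
\[ \tau_n=T\wedge\inf\left\{t<T:\ \big|\log|Z^a_t/Z_t|\big|\ge\beta\mbox{ for some }a\in J_n\right\}. \]

\begin{lemma}\label{spread}
With probability one, $\tau_n<T$ for each $n$, $\tau_n\uparrow T$, and
\[ \max_{a\in J_n}\left(S^a_{\tau_n}+|\Upsilon^a_{\tau_n}-\Upsilon_{T-}|\right)\longrightarrow0 . \]
\end{lemma}

\begin{proof}
Continuity in $a$ gives $\tau_n\uparrow T$. Before $\tau_n$ we have $e^{-2\beta}du\le du^a\le e^{2\beta}du$ for $a\in J_n$. By \eqref{forward},
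\begin{equation}\label{flat}
 S^a_t\le e^\beta S_t\exp\{a_0(1-e^{-2\beta})u_t\}\le Ce^{-\nu u_t/2},
\end{equation}
where $C$ is random but does not depend on $n$ or $a$. Hence $\log\Upsilon^a$ changes by at most $C'e^{-\nu u_t}$ during $[t,\tau_n)$. Since $u_t\to\infty$ as $t\uparrow T$, the limit follows from continuity in $a$ at each time $t<T$, once we know that $\tau_n<T$.

To prove this, compare the parameters $a_0$ and $a'=a_0+\frac1n$. Start them at real points $x,x'$ with $|x|=1$ and $e^{-\beta}\le|x'|\le e^\beta$. While $B$ is held constant, the difference of the squares of the solutions is $x^2-x'^2-2t/n$. So their moduli differ at $t=1$ or at $t=2$. From that time, move $B$ very quickly until the solution nearer to $0$ almost reaches $0$. This produces a continuous driving function for which the ratio of the moduli leaves $[e^{-\beta},e^\beta]$ while both solutions are defined. By continuity, compactness, and the full support of Wiener measure, the ratio leaves this interval with probability at least some $p>0$ from all starting pairs in a neighborhood of this set of real pairs.

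Let $\xi_k$ be the first time that $|Z_t|\le2^{-k}$. On $\{\tau_n=T\}$, \eqref{flat} and scaling show that $\Prob\{\tau_n<T\mid\F_{\xi_k}\}\ge p$ for all large $k$. By L\'evy's zero-one law, $\Prob\{\tau_n=T\}=0$.
\end{proof}

Let $\Lambda=[1,e^{\beta/2}]$.

\begin{lemma}\label{descend}
There are a neighborhood $J$ of $a_0$, constants $c,C,\epsilon_0>0$, and an event of probability $p_0>0$ on which the following holds. There is a continuous map $a\mapsto x^a$ from $J$ to $\Lambda$ such that if $a\in J$ and $0<y\le\epsilon\le\epsilon_0$, then the flow with parameter $a$ started at $x^a+iy$ satisfies, at some time $t\le1$ before it reaches $0$,
\[ |Z^a_t|<3,\qquad S^a_t>c\,\epsilon,\qquad\Upsilon^a_t>(1-C\epsilon)\,y . \]
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the open middle third of $\Lambda$. Let $G_j$ be the event that for all $a\in J$ the reverse flow defining $\phi_j(x)$ avoids $0$ for every $x\in\Lambda$, that $\phi_j(\Lambda)\subset\Lambda'$, and that $\phi_j'<1/2$ on $\Lambda$. The formula for $h'$ shows that $\phi_j'\ge N^{-1/2}$ on $\Lambda$.

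We first estimate $\Prob(G_j)$ for $J=\{a_0\}$ and $N/2\le j<N$. After scaling, we run \eqref{reverse} from points of $\Lambda$ for time $j$. Let $h$ start at $1$ and weight by the martingale $h_v^{1+2a_0}$, stopped at $0$. Then $h$ becomes a Bessel process of dimension $3+2a_0$, and $\log h$ is a Brownian motion with drift $a_0+\frac12$ in the clock $u$. By monotonicity of the real flow, the derivative at every point of $\Lambda$ is at most
\[ e^{a_0u_j}=h_j^{\,2a_0/(2a_0+1)+o(1)} . \]
With weighted probability bounded below, $h_j/\sqrt N$ lies in the middle third of $\Lambda'$ and this bound is $o(\sqrt N)$. For large $N$ this implies $G_j$. Removing the weight gives $\Prob(G_j)\ge cN^{-a_0-1/2}$, and so
\[ \sum_j\Prob(G_j)\ge c\,N^{\frac12-a_0} . \]
Since $a_0<1/2$, we can fix $N$ so that the sum exceeds $1$. The conditions are open, so it still exceeds $1$ for a small compact neighborhood $J$. By Lemma \ref{tree}, with positive probability there is a good infinite word. Let $t_k$ and $\Phi_k$ be the times and maps in \eqref{compose} for its initial segments.

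The intervals $\Phi^a_k(\Lambda)$ are nested and have length at most $2^{-k}$. They shrink to a point $x^a$, which is continuous in $a$. We can write $x^a=\Phi_k(x_k)$ with $x_k\in\Lambda'$. If $\rho_k=\Phi_k'(x_k)$, then $\rho_0=1$ and $N^{-1/2}\le\rho_{k+1}/\rho_k\le1/2$. Choose $k$ with
\[ \epsilon N^{-1/2}\le y/\rho_k\le\epsilon . \]
By reflection, $\Phi_k$ is univalent on the disk of radius $|\Lambda|/3$ about $x_k$. So its inverse $g$ is univalent on the disk of radius $\rho_k|\Lambda|/12$ about $x^a$. The distortion theorem gives
\[ g(x^a+iy)=x_k+\frac{iy}{\rho_k}\,[1+O(\epsilon)],\qquad g'(x^a+iy)=\frac{1+O(\epsilon)}{\rho_k}. \]
Since $Z_{t_k}=N^{-k/2}g$, the three inequalities hold at $t=t_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reopen}]
For $t<T^a(z)$ let $\psi_t^a:\Disk\to H_t^a$ be the conformal map with $\psi_t^a(0)=z$ and $(\psi_t^a)'(0)=2\Upsilon_t^a$. Fix a pattern $\cQ$ in $\Disk$ and a small $\epsilon>0$. Let $c,C$ be as in Lemma \ref{descend}. Let $\cA_\eta$ be the event that there are rational $a,t$ with
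\[ |a-a_0|<\eta,\quad|t-T|<\eta,\quad t<T^a(z),\quad\Upsilon_t^a>(1-2C\epsilon)\Upsilon_{T-}, \]
such that the chain with parameter $a$ carves $\psi_t^a(\cQ)$ during $(t,T+\eta)$. We first show that $\cA=\bigcap_\eta\cA_\eta$ has probability one.

Write $\tau=\tau_n$ and $\ell=\min_{a\in J_n}|X^a_\tau|$. Suppose that $n$ is large and $\max_{J_n}S_\tau^a$ is small. Then the $X_\tau^a$ all have the same sign, which by symmetry we take to be positive. By the definition of $\tau$, the points $Z_\tau^a/\ell$ have imaginary part at most $\epsilon$, and their real parts cover $\Lambda$. Apply Lemma \ref{descend} to the Brownian motion after $\tau$, rescaled by $\ell$. On its event, the intermediate value theorem gives an $a\in J_n$ with $X_\tau^a/\ell=x^a$. Thus, with conditional probability at least $p_0$ given $\F_\tau$, there is a pair $(a,t)\in J_n\times[\tau,\tau+2\ell^2)$ with
\[ t<T^a(z),\qquad|Z_t^a|<3\ell,\qquad S_t^a>c\,\epsilon,\qquad\Upsilon_t^a>(1-C\epsilon)\Upsilon^a_\tau . \]
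The set $\Sigma$ of such pairs is relatively open, so it then contains a rational pair.

Let $\cA^n$ be the event that for some rational $(a,t)\in\Sigma$ the chain with parameter $a$ carves $\psi_t^a(\cQ)$ during $(t,t+9C_1\ell^2)$. For $(a,t)\in\Sigma$, the M\"obius map $Z_t^a\circ\psi_t^a/|Z_t^a(z)|$ lies in a compact family that depends only on $c\epsilon$. We take $C_1,p_1$ from Lemma \ref{carve} for this family. By scaling and the Markov property, $\Prob(\cA^n\mid\F_t)\ge p_1$ on $\{(a,t)\in\Sigma\}$ for each rational pair. Doob's maximal inequality for the martingale $\Prob(\cA^n\mid\F_t)$ gives
\[ \Prob(\cA^n\mid\F_{\tau_n})\ge p_0p_1 . \]
By Lemma \ref{spread}, with probability one this holds for all large $n$. Also $\ell\to0$, and for all large $n$ the event $\cA^n$ implies $\cA_\eta$. The events $\cA_\eta$ decrease as $\eta\downarrow0$. Therefore
\[ \Prob(\cA\cap G)\ge p_0p_1\,\Prob(G),\qquad G\in\textstyle\bigcup_n\F_{\tau_n}. \]
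All martingales of the Brownian filtration are continuous, so these $\sigma$-algebras generate $\F_T$. The inequality extends to all $G\in\F_T$. But $\cA\in\bigcap_\eta\F_{T+\eta}=\F_T$, and taking $G=\cA^c$ shows that $\Prob(\cA)=1$.

We may assume that $\cA$ holds for all rational $z$, $\cQ$, and small rational $\epsilon$. Given $\cP$, choose a rational $z$ in its bubble. By the Carath\'eodory kernel theorem, $\psi_t^{a_0}$ converges as $t\uparrow T$ to a conformal map $\psi$ with $\psi'(0)=2\Upsilon_{T-}$. Its image is the component of the interior of $\bigcap_{t<T}H_t$ that contains $z$, and so it contains the bubble. Choose a rational $\cQ$ tighter than $\psi^{-1}(\cP)$. By the Schwarz lemma and compactness, we can choose $\epsilon$ so that $g(\cQ)$ is still tighter than $\psi^{-1}(\cP)$ for every univalent $g:\Disk\to\Disk$ with $g(0)=0$ and $g'(0)\ge1-2C\epsilon$.

Take pairs $(a,t)$ from $\cA_\eta$ with $\eta\to0$. Along a subsequence, $\psi_t^a$ converges to a univalent map. Its image lies in $H_s$ for each $s<T$, because $H^a_t\subset H^a_s$ eventually and $f^a_s\to f_s$. The limit is therefore $\psi\circ g$ with $g$ as above. Far along the subsequence, $\psi_t^a(\cQ)$ is tighter than $\cP$, and the chain carves $\cP$.
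\end{proof}

\subsection{Controlling the rest of the curve}

The parameter in Proposition \ref{reopen} is chosen after looking at the path, so it might reopen other bubbles as well. We prevent this by making the choice depend only on a short time interval.

\begin{proposition}\label{surgery}
With probability one the following holds. Let $a$ be rational, and let $\cP$ be a pattern in a bubble of $\gamma^a$ closed at time $T$. There are rational $a_n\to a$ such that
\begin{enumerate}
\item[(a)] the chain with parameter $a_n$ carves $\cP$ during $(T-\frac1n,T+\frac1n)$;
\item[(b)] the record of every rational interval not containing $T$ converges to its record at $a$;
\item[(c)] $f_s^{a_n}\to f_s^a$ uniformly on bounded subsets of $\overline\Half$ for every rational $s\ne T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $a$, a rational interval $[s_-,s_+]$, and a rational pattern $\cQ$ in $\Half$. Let $b_m$ be the first rational, in a fixed enumeration, such that $|b_m-a|<1/m$ and the chain started at time $s_-$ with parameter $b_m$ carves $\cQ$ during $(s_-,s_+)$. Put $b_m=a$ if there is none. Then $b_m$ depends only on the increments of $B$ in $[s_-,s_+]$. By independence and Lemma \ref{record}, the records at $b_m$ of all rational intervals disjoint from $(s_-,s_+)$ converge in probability. They converge almost surely along a subsequence. We may assume this for all of the countably many choices of $a,s_\pm,\cQ$.

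Given $\cP$ and $n$, take rational $s_-<T<s_+$ within $1/n$ of $T$, and a rational $\cQ$ tighter than $Z^a_{s_-}(\cP)$. By Proposition \ref{reopen} for the chain started at $s_-$, the search for $b_m$ succeeds for every $m$. For large $m$ the pattern $f_{s_-}^{b_m}(\cQ)$ is tighter than $\cP$, which gives (a). Taking $a_n=b_m$ far enough along the subsequence, we also get (b) by a diagonal argument.

Part (c) is contained in (b) if $s<T$. Suppose that $s>T$ and $w_n\to w$ in $\overline\Half$. We omit the superscript $a$. The time $T$ is one of the stopping times $T(z)$ with $z$ rational. So $K_{T,s}$ contains a half disk about $0$, and $v=f_{T,s}(w)\ne0$. Given $0<\delta<|v|/3$, choose rational $s_-<T<s_+<s$ so close together that the bound \eqref{displace} is at most $\delta$ on all subintervals of $[s_-,s_+]$, for all parameters. Then
\[ f_s^{a_n}(w_n)=f_{s_-}^{a_n}\circ f^{a_n}_{s_-,s_+}\circ f^{a_n}_{s_+,s}(w_n). \]
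The outer two maps converge by (b). Hence every limit point of this sequence has the form $f_{s_-}(v')$ with $|v'-v|\le2\delta$. Since $|v'|>\delta$, we have $v'\notin K_{s_-,T}$. Thus $v'=f_{s_-,T}(v'')$ with $|v''-v|\le3\delta$, and the limit point is $f_T(v'')$. As $\delta\to0$ this tends to $f_T(v)=f_s(w)$.
\end{proof}

A {\em cell} for a rational parameter is a pair $(I,E)$, where $I$ is a rational interval and $E$ is a nonempty, compact, totally disconnected set enclosed during $I$. Its {\em size} is $\diam A_I$. Note that $A_I$ contains both $E$ and $\gamma(I)$. A {\em family} is a finite set of cells with disjoint intervals. To {\em refine} a family is to replace each cell $(I,E)$ by finitely many cells whose intervals lie in $I$ and whose sets partition $E$.

\begin{lemma}\label{refine}
On the event of Proposition \ref{surgery}, suppose we have a family for a rational $a$, and let $\epsilon>0$, $t_0<\infty$. There are a rational $a'$ with $|a'-a|<\epsilon$ and a refinement that is a family for $a'$, whose cells have size less than $\epsilon$ and whose intervals have total length less than $\epsilon$. Moreover, for $t\le t_0$,
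\[ |\gamma^{a'}(t)-\gamma^a(t)|<\epsilon+\delta(t), \]
where $\delta(t)$ is the size of the original cell whose interval contains $t$, or $0$ if there is none.
\end{lemma}

\begin{proof}
Consider one cell $(I,E)$. Since $E$ is compact and totally disconnected, it is covered by finitely many disjoint closed polygons $P_i$ of arbitrarily small diameter, each of which meets $E$. (Take a thin polygonal neighborhood of $E$ and fill in the holes.) Enlarging them slightly gives a pattern in the bubble with $\diam O_i<\epsilon$. Apply Proposition \ref{surgery}. For large $n$, the carving replaces $(I,E)$ by cells $(I_i,E\cap P_i)$ of size less than $\epsilon$ and total length at most $2/n$.

By Lemma \ref{stable}, the other cells remain cells, and their sizes increase by at most $o(1)$. The curve moves by $o(1)$ on $[0,t_0]\setminus I$. On $I$ it moves by at most $\diam A_I+o(1)$. Now treat the original cells one after another, making each error sufficiently small.
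\end{proof}

\subsection{Proofs of Theorems \ref{main}(iii) and \ref{cantor}}

We work on the event of Proposition \ref{surgery}; the rest of the argument is deterministic. We write $d(a)=1+\frac1{4a}$.

For Theorem \ref{main}(iii), fix a compact, totally disconnected planar set $E_*$ of dimension $D$, with positive area if $D=2$. Enumerate the rational intervals as $I_1,I_2,\ldots$. We construct rational $a_k$, numbers $\epsilon_k\le|I_k|$, and families ${\cal C}_k$ for $a_k$. The cells of ${\cal C}_k$ will have size less than $\epsilon_k$, and the union $W_k$ of their intervals will have length less than $\epsilon_k$. Start with any rational $a_1$, a small $\epsilon_1$, and ${\cal C}_1$ empty.

Suppose that stage $k$ is complete. Since $a_k$ is rational, $\hdim\gamma^{a_k}[0,k]\le d(a_k)$. Cover this compact set by finitely many open disks whose diameters, raised to the power $d(a_k)+\frac1k$, have sum less than $2^{-k}$. Let $U_k$ be their union. Choose $\epsilon_{k+1}\le\min\{\epsilon_k/2,|I_{k+1}|\}$ so that $U_k$ contains the closed $6\epsilon_{k+1}$-neighborhood of $\gamma^{a_k}[0,k]$.

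Choose a rational interval $I\subset I_k\setminus W_k$ so short that $\diam A_I<\epsilon_{k+1}$. Some bubble is closed in the interior of $I$, because the hull swallows a half disk immediately after the left endpoint and the curve has no interior. Put a small similar copy $E_k$ of $E_*$ in this bubble, and add the cell $(I,E_k)$ to ${\cal C}_k$. Apply Lemma \ref{refine} with $\epsilon=\epsilon_{k+1}$ and $t_0=k$ to get $a_{k+1}$ and ${\cal C}_{k+1}$. Then
\begin{equation}\label{cauchy}
 |\gamma^{a_{k+1}}(t)-\gamma^{a_k}(t)|\le
 \begin{cases}2\epsilon_k,&t\in[0,k],\\ 2\epsilon_{k+1},&t\in[0,k]\setminus W_k.\end{cases}
\end{equation}

Thus $a_k$ converges to some $a$ within $\epsilon_1$ of $a_1$, and $\gamma^{a_k}$ converges locally uniformly to a curve $\gamma$. Let $H$ be the unbounded component of $\Half\setminus\gamma[0,t]$. Each compact subset of $H$ lies in $H_t^{a_k}$ for large $k$, and each boundary point of $H$ is a limit of points outside $H_t^{a_k}$. So $H$ is the Carath\'eodory kernel of these domains. Since $f_t^{a_k}\to f_t^a$, we have $H=H_t^a$. Hence the chain with parameter $a$ is generated by $\gamma$.

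If $(I,E)$ is a cell at some stage, then at each later stage $k$ every point of $E$ is within $\epsilon_k$ of $\gamma^{a_k}(I)$. So $E\subset\gamma(I)$. In particular,
\begin{equation}\label{contains}
 E_k\subset\gamma(I_k)\quad\mbox{for every }k .
\end{equation}

Now consider any time $t$. Suppose first that $t\in W_k$ for all $k\ge k_0$. The cell added at stage $k$ has its interval outside $W_k$, so the cells containing $t$ all descend from ${\cal C}_{k_0}$. Then $\gamma^{a_k}(t)$ is within $\epsilon_k$ of the compact set $\bigcup_{j<k_0}E_j$, and $\gamma(t)$ belongs to this set. Otherwise $t\notin W_k$ for infinitely many $k$. For such $k\ge t$, \eqref{cauchy} gives $|\gamma(t)-\gamma^{a_k}(t)|\le6\epsilon_{k+1}$, so $\gamma(t)\in U_k$. The points that lie in infinitely many $U_k$ form a set of dimension at most $d(a)$. Therefore
\begin{equation}\label{rest}
 \hdim\Big(\gamma[0,\infty)\setminus\bigcup_kE_k\Big)\le d(a).
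\end{equation}
If $d(a_1)<D$ and $\epsilon_1$ is small, then \eqref{contains} and \eqref{rest} show that every segment of $\gamma$ has dimension exactly $D$, and positive area if $D=2$. Since $a_1$ is any rational with $d(a_1)<D$ and $\epsilon_1$ is arbitrarily small, this proves Theorem \ref{main}(iii).

For Theorem \ref{cantor} we may assume that $E$ is nonempty. Start with a single cell $(I,E)$ for the parameter $2/\kappa_0$. Refine it once with $\epsilon=\epsilon_1$ to get $a_1$ and ${\cal C}_1$, and run the construction without adding new cells. The argument above gives $E\subset\gamma(I)$ and $\hdim(\gamma[0,\infty)\setminus E)\le d(a)$. A short initial segment of $\gamma$ misses $E$, so the reverse inequality follows from Theorem \ref{main}(i). \qed

\begin{thebibliography}{00}

\bibitem{Beffara} V. Beffara (2008). The dimension of the SLE curves, Annals of Probab. {\bf 36}, 1421--1452.

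\bibitem{BMS} D. Beliaev, V. Margarint, and A. Shekhar (2020). Continuity of zero-hitting times of Bessel processes and welding homeomorphisms of $SLE_\kappa$, arXiv:2004.10262.

\bibitem{Falconer} K. Falconer (1990). {\em Fractal Geometry: Mathematical Foundations and Applications}, Wiley.

\bibitem{FTY} P. Friz, H. Tran, and Y. Yuan (2021). Regularity of SLE in $(t,\kappa)$ and refined GRR estimates, Probab. Theory Related Fields {\bf 180}; arXiv:1906.11726.

\bibitem{JRW} F. Johansson Viklund, S. Rohde, and C. Wong (2014). On the continuity of $SLE_\kappa$ in $\kappa$, Probab. Theory Related Fields {\bf 159}; arXiv:1206.1956.

\bibitem{LBook} G. Lawler (2005). {\em Conformally Invariant Processes in the Plane}, Amer. Math. Soc.

\bibitem{L} G. Lawler (2007). Dimension and natural parametrization for SLE curves, arXiv preprint, December 2007.

\bibitem{LR} G. Lawler and M. Rezaei (2015). Minkowski content and natural parameterization for the Schramm-Loewner evolution, Annals of Probab. {\bf 43}, 1082--1120.

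\bibitem{MW} J. Miller and H. Wu (2017). Intersections of SLE paths: the double and cut point dimension of SLE, Probab. Theory Related Fields {\bf 167}; arXiv:1303.4725.

\bibitem{OpenAI} OpenAI (2026). An explicit exact Hausdorff gauge for SLE, preprint, github.com/openai/math.

\bibitem{RS} S. Rohde and O. Schramm (2005). Basic properties of SLE, Annals of Math. {\bf 161}; arXiv:math/0106036.

\bibitem{Schramm} O. Schramm (2000). Scaling limits of loop-erased random walks and uniform spanning trees, Israel J. Math. {\bf 118}, 221--288.

\bibitem{Z1} D. Zhan (2026). An exact Hausdorff measure as natural length for SLE, arXiv:2610.15066.

\bibitem{Z2} D. Zhan (2026). Uniform dimension theorem for SLE in natural time, arXiv:2611.02493.

\end{thebibliography}
\end{document}
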